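\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{axB}{Axiom B}
\newtheorem*{axD}{Axiom D}
\newtheorem*{axI}{Axiom I$^0$}
\newtheorem*{axA}{Axiom A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Rev}{\mathcal{R}}
\newcommand{\BR}{\mathrm{BR}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\m}[1]{\mathsf{#1}}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1---#2.}}

\begin{document}

\title[Axiomatic Selection in All Finite Games]{Axiomatic Equilibrium Selection in All Finite Games:\\ Backward Induction and the Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

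\begin{abstract}
A component of Nash equilibria is essential if its fixed-point index is nonzero. We characterize essentiality axiomatically on the domain of all finite games. Suppose that solutions are unaffected by duplicate strategies, by dummy players, and by weakly dominated strategies that create no new equilibria. Then solutions satisfy backward induction if and only if every solution is an essential component. Govindan and Wilson reached this conclusion for generic extensive-form games from a stronger invariance axiom, and left the general case open. The result follows from an exact description of what backward induction can select. The sets of proper, or of quasi-perfect, equilibria that result from making such additions to a game are precisely the closed semialgebraic sets of its Nash equilibria that meet every essential component.
\end{abstract}

\maketitle

\section{Introduction}

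Kohlberg and Mertens (\cite{KM}, henceforth KM) proposed that the choice among Nash equilibria be governed by a few principles of rational decision, chief among them backward induction and invariance to the way a game is described. The leading solution concepts that respect these two principles are Mertens's stable sets \cite{M} and the components with nonzero index \cite{R94,GW05}, called essential components. Both are defined through algebraic topology. A central question of the program is whether the principles force that topology on us.

Govindan and Wilson showed that they do when payoffs are generic, first for two players \cite{GW12} and then for any number (\cite{GW}, henceforth GW). GW give one list of axioms that leads to stable sets and a second, Axioms B, D, and I, that leads to essential components. Both theorems concern extensive-form games whose payoffs avoid a lower-dimensional set. Symmetries, ties, and payoff-irrelevant moves, as in voting, auctions, and cheap talk, routinely fall outside such a guarantee. In their last section GW pose the problem of extending the theory to all finite games.

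This paper solves that problem for essentiality. We keep two of the axioms. Axiom B asks that a solution contain a quasi-perfect equilibrium of every extensive form of the game. Axiom D asks that solutions be unchanged by the addition of weakly dominated strategies that create no new equilibria. We replace Axiom I, which concerns embeddings in larger games, by a very special case: solutions are unchanged by duplicate strategies and by dummy players, who affect no one and care about nothing. Theorem \ref{thm:axioms} states that essentiality satisfies the three axioms and that, \emph{in every finite game}, any solution concept that satisfies them selects only essential components.

Behind this lies an exact statement. Call a game a neutral extension of $G$ if it is obtained from $G$ by the operations just listed. It has the same Nash equilibria as $G$, up to relabeling, but it may have different proper equilibria. Theorem \ref{thm:range} shows that a set is the set of proper equilibria of some neutral extension of $G$ if and only if it is a closed semialgebraic set of equilibria that meets every essential component. The same holds for quasi-perfect equilibria. In particular, one may choose any one equilibrium from each essential component and make these the only backward induction equilibria. The index is thus the only substantive constraint on backward induction that survives neutral extension. As an application we answer another question of GW: solutions cannot be required to persist, as subsets of solutions, when arbitrary weakly dominated strategies are added (Corollary \ref{cor:impossible}).

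In a generic extensive-form game, the index of a component is determined up to sign by a fixed-point problem in behavior and beliefs off the equilibrium path, and the proof in GW works with that problem. No such reduction is available in general. With three players, an isolated and completely mixed equilibrium can have index zero, and then nothing happens off the path. We work instead with small payoff bonuses that are paid when a dummy player trembles. The difficulty is that the extension is chosen once, while the trembles shrink to zero at rates that we do not control. Three ideas overcome it. First, a triviality theorem of semialgebraic geometry carries one rule for destroying equilibria to all smaller scales. Second, this rule can be reduced to a finite table indexed by the signs of finitely many polynomials, and dummy players can evaluate those signs exactly along any sequence of trembles. Third, two rounds of dominated strategies force the bonuses to be large relative to the mistakes of the original players.

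We draw on earlier work in several places. From GW we take the plan of turning a topological obstruction into a failure of backward induction, and the device of letting a player replace a provisional choice by a slightly dominated one. The use of Hopf's extension theorem to remove fixed points goes back to O'Neill \cite{O}, and was brought to games in \cite{GW05,GLP,GLP2}. The analogs of O'Neill's theorem in \cite{GW05,GLP2} perturb the payoffs, and the enlarged game depends on the size of the perturbation. Pahl and Pimienta \cite{PP} remove that dependence for generic extensive forms. Here the payoffs of $G$ are never perturbed and its Nash equilibria never move. Auxiliary players who compute polynomials appear in the universality theorems for Nash equilibria \cite{B,D,VV}. Grigis De Stefano \cite{G} defines a refinement by means of added dominated strategies and irrelevant players.

Section 2 fixes notation, Section 3 presents the axioms, and Section 4 states the results and examines the role of each axiom. Section 5 describes the table of bonuses, which Section 6 uses to prove Theorem \ref{thm:range}. Section 7 lists what remains open. The appendices contain the proofs deferred from Sections 2, 3, and 5.

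\section{Finite Games}

A finite game $G$ has a set $\N$ of players, finite sets $S_n$ of pure strategies, and payoff functions $G_n$. The space of mixed profiles is $\Sigma=\prod_n\Sigma_n\subset\R^m$, where $m=\sum_n|S_n|$. Norms are Euclidean. Define $V:\Sigma\to\R^m$ by $V_{n,s}(\s)=G_n(s,\s_{-n})$, and let $\BR$ be the best-reply correspondence. A pure strategy is weakly dominated if some mixed strategy does at least as well against every profile and strictly better against some. All extensive forms have perfect recall.

The Nash equilibria form a compact semialgebraic set, which has finitely many connected components. The \emph{index} of a component is the fixed-point index of $\BR$ over a closed neighborhood of it that contains no other equilibria. We use the standard properties of the fixed-point index for convex-valued upper semicontinuous correspondences \cite{Mc}. The indices of the components sum to one, and a strict equilibrium has index one.

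\begin{definition}
A component of Nash equilibria is \emph{essential} if it has nonzero index, and \emph{inessential} otherwise.
\end{definition}

A completely mixed profile $\s$ is $\e$-proper if $V_{n,s}(\s)<V_{n,s'}(\s)$ implies $\s_{n,s}\le\e\s_{n,s'}$. A \emph{proper equilibrium} is a limit of $\e$-proper profiles as $\e\to0$ \cite{My}. In an extensive form, call an action optimal against a completely mixed behavioral profile if it is the first move of an optimal continuation strategy at its information set.

\begin{definition}
A behavioral profile $b$ is \emph{quasi-perfect} if it is the limit of completely mixed behavioral profiles $b^k$ such that every action to which $b$ gives positive probability, at any information set, is optimal against every $b^k$.
\end{definition}

Proper and quasi-perfect equilibria are Nash equilibria. Van Damme \cite{vD} proved that a proper equilibrium of the normal form of an extensive-form game is realization equivalent to a quasi-perfect equilibrium. We call a mixed profile quasi-perfect when it is so equivalent. The following fact is well known, and Appendix A recalls its proof.

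\begin{proposition}\label{prop:proper}
Every essential component contains a proper equilibrium.
\end{proposition}

A \emph{solution concept} $\varphi$ assigns to every finite game $G$ a nonempty collection $\varphi(G)$ of nonempty, closed, connected sets of its Nash equilibria, the solutions of $G$. \emph{Essentiality} is the solution concept whose solutions are the essential components.

\section{The Axioms}

\subsection{Backward Induction}
The first axiom is that of GW.

\begin{axB}
For every extensive-form game $\Gamma$, each solution of the normal form of $\Gamma$ contains a quasi-perfect equilibrium of $\Gamma$.
\end{axB}

\subsection{Addition of Dominated Strategies}
Say that $\bar G$ is obtained from $G$ by \emph{adding weakly dominated strategies} if the two games have the same players, $G$ is the restriction of $\bar G$ to smaller strategy sets, and each new strategy is weakly dominated in $\bar G$. We regard $\Sigma$ as a face of $\bar\Sigma$. Against any profile of $\bar G$, each player then has a best reply among his old strategies. This is clear against a completely mixed profile, and follows in general by taking limits. Hence every equilibrium of $G$ is an equilibrium of $\bar G$.

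The added strategies are \emph{irrelevant} if no equilibrium of $\bar G$ uses them, so that the two games have the same equilibria. (GW say weakly irrelevant.) The second axiom is also theirs.

\begin{axD}
If $\bar G$ is obtained from $G$ by adding irrelevant weakly dominated strategies, then $\varphi(\bar G)=\varphi(G)$.
\end{axD}

\subsection{Invariance}

\begin{definition}
A game $\tilde G$ with players $\N\cup O$ is a \emph{redescription} of $G$ if there are surjections $f_n:\tilde S_n\to S_n$, $n\in\N$, such that $\tilde G_n(\tilde s)=G_n((f_l(\tilde s_l))_{l\in\N})$ for $n\in\N$, and $\tilde G_o\equiv0$ for $o\in O$. The set $O$ may be empty. The induced map from $\tilde\Sigma$ to $\Sigma$ is denoted $f$.
\end{definition}

Thus a redescription lists some pure strategies more than once and adds dummy players.

\begin{axI}
If $\tilde G$ is a redescription of $G$, then $\varphi(G)=\{f(\tilde\Sigma^*)\mid\tilde\Sigma^*\in\varphi(\tilde G)\}$.
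\end{axI}

A redescription is an embedding in each of the senses considered in \cite{GW12} and GW. So Axiom I$^0$ is implied by each of their invariance axioms, including Axioms I and I$^*$.

\begin{definition}
A \emph{neutral extension} of $G$ is a game obtained from $G$ by finitely many steps, each of which is a redescription or an addition of irrelevant weakly dominated strategies.
\end{definition}

Composing the maps of the redescriptions gives a continuous semialgebraic map from the equilibria of a neutral extension onto those of $G$. We denote it by $f$ as well, and call $f(\cdot)$ the \emph{projection}. The next result is proved in Appendix A.

\begin{proposition}\label{prop:index}
The components of equilibria of a neutral extension of $G$ are the sets $f^{-1}(C)$, where $C$ is a component of $G$, and $f^{-1}(C)$ has the same index as $C$.
\end{proposition}

\section{The Main Results}

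\begin{theorem}\label{thm:axioms}
Essentiality satisfies Axioms B, D, and I$^0$. If $\varphi$ is any solution concept that satisfies these axioms, then for every finite game $G$, every solution in $\varphi(G)$ is an essential component.
\end{theorem}

So essentiality is the largest solution concept that satisfies the axioms. It is not the only one, since the components with positive index satisfy them too. Essential components contain proper equilibria and stable sets in the sense of Mertens \cite{DR}, which gives the following.

\begin{corollary}
For a solution concept that satisfies Axioms D and I$^0$, the following are equivalent:
\begin{enumerate}
\item it satisfies Axiom B;
\item every solution of every finite game contains a proper equilibrium;
\item every solution of every finite game contains a stable set;
\item every solution of every finite game is an essential component.
\end{enumerate}
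\end{corollary}

Here (3) implies (2) because stable sets contain proper equilibria \cite{M}. Theorem \ref{thm:axioms} is a consequence of the next result, which makes no reference to solution concepts.

\begin{theorem}\label{thm:range}
For a finite game $G$ and a set $K\subseteq\Sigma$, the following are equivalent:
\begin{enumerate}
\item $K$ is a closed semialgebraic set of Nash equilibria that meets every essential component;
\item $K$ is the projection of the set of proper equilibria of a neutral extension of $G$;
\item $K$ is the projection of the set of quasi-perfect equilibria of an extensive-form game whose normal form is a neutral extension of $G$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:axioms}]
Essentiality satisfies Axiom B by Proposition \ref{prop:proper} and van Damme's theorem, and Axioms D and I$^0$ by Proposition \ref{prop:index}.

Let $\varphi$ satisfy the axioms, and suppose that $\Sigma^*\in\varphi(G)$ contains no essential component. From each essential component choose a point outside $\Sigma^*$, and let $K$ be the finite set of these points. Let $\Gamma$ be the extensive-form game given by Theorem \ref{thm:range}(3). By Axioms D and I$^0$, the normal form of $\Gamma$ has a solution that projects onto $\Sigma^*$. By Axiom B this solution contains a quasi-perfect equilibrium, whose projection lies in $K\cap\Sigma^*=\emptyset$. This contradiction shows that $\Sigma^*$ contains an essential component. Being a connected set of equilibria, it equals that component.
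\end{proof}

\subsection{Comparison with the Generic Case}
Theorem 6.5 of GW states that Axioms B, D, and I force the solutions of the reduced normal form of a generic extensive-form game to be essential components. Theorem \ref{thm:axioms} removes the genericity and the passage to the reduced normal form. It also shows that, for this conclusion, Axiom I can be cut down to Axiom I$^0$. We never assume that solutions survive the addition of outsiders who have interests of their own or who can override a player's choice. The proof does not use the closedness of solutions, and uses connectedness only in its last sentence. Without these two requirements, the axioms still imply that every solution contains an essential component.

\subsection{Adding Arbitrary Dominated Strategies}
GW (Section 4) consider the following axiom, which allows the added strategies to create equilibria. They ask what it implies and whether essentiality satisfies it.

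\begin{axA}
If $\bar G$ is obtained from $G$ by adding weakly dominated strategies, then each solution of $G$ is contained in a solution of $\bar G$.
\end{axA}

By itself the axiom is consistent, for it is satisfied by selecting all components. But it cannot be combined with backward induction and invariance.

\begin{corollary}\label{cor:impossible}
No solution concept satisfies Axioms A, B, and I$^0$. In particular, essentiality violates Axiom A.
\end{corollary}

\begin{proof}
Let $\varphi$ satisfy the three axioms. We first show that no solution of any game lies in an inessential component $C$. Suppose one does. Apply Theorem \ref{thm:range}(3) with $K$ the union of the essential components, and follow the steps of the resulting extension. At each step, Axiom I$^0$ or Axiom A supplies a solution of the larger game, and by connectedness it projects into $C$. The last of these solutions contains no quasi-perfect equilibrium, contrary to Axiom B.

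Now consider the game
\[
\begin{array}{c|ccc}
 & L & R & X\\ \hline
T & 1,1 & 0,0 & 0,-1\\
B & 0,0 & 1,1 & 0,-1\\
T' & 1,0 & 0,1 & -1,-1
\end{array}
\]
It is obtained from the coordination game on $\{T,B\}\times\{L,R\}$ by adding the dominated strategies $T'$ and $X$. One of its components is the strict equilibrium $(B,R)$. The remaining equilibria form a path with successive vertices
\[
(T,L),\quad (\tfrac12T+\tfrac12T',L),\quad (\tfrac12T+\tfrac12T',\tfrac12L+\tfrac12R),\quad (\tfrac12T+\tfrac12B,\tfrac12L+\tfrac12R).
\]
This component has index zero, since the indices sum to one. By Axiom A and the first paragraph, neither $(T,L)$ nor the mixed equilibrium is a solution of the coordination game. By the symmetric construction, neither is $(B,R)$. So the coordination game has no solution.
\end{proof}

\subsection{The Logical Independence of the Axioms}\label{sec:indep}
Selecting all components satisfies Axioms D and I$^0$ but not the conclusion of Theorem \ref{thm:axioms}. Stability satisfies Axioms B and I$^0$ (GW, Theorem 6.1), and selects proper subsets of components. Two finer points deserve attention: the dummy players cannot be dropped from Axiom I$^0$, and Axiom D cannot be confined to strict dominance. Both can be seen in the game $G^*$:
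\[
\begin{array}{c|cc}
 & L & R\\ \hline
T & 0,0 & 0,0\\
B & 0,0 & 0,-1
\end{array}
\]
Its equilibria are the profiles that give $(B,R)$ probability zero, and they form one component. The \emph{core} of a game is its restriction to the strategies that are used in some equilibrium. Call $H$ a \emph{cover} if its core is a redescription of $G^*$ and the equilibria of $H$ are exactly those of its core. Let $\Sigma^*(H)$ be the set of equilibria of $H$ that use no copy of $R$. It is a face of the strategy space and is not a component.

\emph{Dummy players.} Select $\Sigma^*(H)$ in each two-player cover, and the essential components in all other games. The class of two-player covers is closed under adding and deleting duplicates or irrelevant dominated strategies. So this concept satisfies Axiom D, and Axiom I$^0$ for $O=\emptyset$.

For Axiom B, let $\s$ be a proper equilibrium of a two-player cover, the limit of $\e_k$-proper profiles $\s^k$, and let $s$ be a copy of $B$. Then $s$ is a best reply to $\s_2$, so for large $k$ every inferior reply to $\s_2$ has probability at most $\e_k\s^k_{1,s}$. Also, for large $k$, $\s_1^k$ lies in the polyhedral cone of those $x\in\R_+^{S_1}$ to which $\s_2$ is a best reply. Write $\s_1^k$ as a nonnegative combination of the finitely many generators of this cone. The generators that put weight on an inferior reply have coefficients $O(\e_k\s^k_{1,s})$. Hence some generator $x$, normalized to be a mixed strategy, uses $s$ and uses only best replies to $\s_2$. Then $(x,\s_2)$ is an equilibrium that uses a copy of $B$, so $\s\in\Sigma^*(H)$.

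\emph{Strict dominance.} Now select $\Sigma^*(H)$ in each cover, with any number of players, in which every strategy outside the core is an inferior reply to every equilibrium. Select the essential components elsewhere. This concept satisfies Axiom I$^0$, and Axiom D for strictly dominated strategies.

For Axiom B, take fixed points of the correspondence \eqref{eq:myerson} of Appendix A, with $\e_1=\e$ and $\e_n=\e^{|S_1|+1}$ for $n\ne1$. Along a sequence $\e\to0$ they converge to a proper equilibrium. The total probability $\lambda$ of the copies of $B$ is at least $\e^{|S_1|}/|S_1|$, and every strategy outside the core has probability $O(\e\lambda)$. So a copy of $L$ earns $\lambda-O(\e\lambda)>0$ more than a copy of $R$, and the limit lies in $\Sigma^*(H)$.

\section{A Finite Table of Bonuses}

Fix a game $G$ and a set $K$ as in Theorem \ref{thm:range}(1). The case $m=1$ is trivial, so assume $m\ge2$. Let $r:\R^m\to\Sigma$ be the nearest-point retraction. It is semialgebraic and nonexpansive, and $r(\s+x)=\s$ if and only if each $\s_n$ is supported on the largest coordinates of $x_n$. As in \cite{KM,GPS}, define
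\[
\iota(\s)=\s+V(\s),\qquad F(z)=z-\iota(r(z))\quad(z\in\R^m).
\]
The map $F$ is semialgebraic and Lipschitz, and it is proper because $F(z)-z$ is bounded. The map $\iota$ is a homeomorphism from the set of equilibria onto $F^{-1}(0)$, with inverse $r$. The index of a component $C$ can be computed from the map $r\circ\iota$ \cite{GPS,DG}, and hence, by commutativity, from $\iota\circ r$. It therefore equals the degree of $F$ on an isolating neighborhood of $\iota(C)$.

Suppose that each strategy $s$ of each player $n$ is awarded a bonus $\beta_{n,s}$. If $\s$ is an equilibrium with these bonuses, then $F(\iota(\s)+\beta)=\beta$. We need an approximate form of this identity.

\begin{lemma}\label{lem:residual}
There is a constant $L>0$, depending only on $G$, with the following property. Let $\s\in\Sigma$, $\beta\in\R^m$, and $\e\ge0$. Suppose that, for every $n$, the strategies $s$ for which $V_{n,s}(\s)+\beta_{n,s}$ is more than $\e$ below its maximum over $S_n$ have total probability at most $\e$ under $\s_n$. Then $\|F(\iota(\s)+\beta)-\beta\|\le L\e$.
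\end{lemma}

Let $d(z)$ be the distance from $z$ to the nonempty compact set $\iota(K)$. The next proposition gives a finite rule for choosing a bonus $ty$, at any small scale $t$, so that $F(z)$ stays well away from $ty$ unless $z$ is close to $\iota(K)$. Given polynomials $P_1,\dots,P_J$ in $(z,t)$, call a sign vector $\xi\in\{-1,1\}^J$ \emph{consistent} with $(z,t)$ if $\xi_jP_j(z,t)\ge0$ for all $j$. Every point has at least one consistent sign vector.

\begin{proposition}\label{prop:table}
There exist $t_0>0$, polynomials $P_1,\dots,P_J$ on $\R^{m+1}$, vectors $v_\xi\in\R^m$ with $\|v_\xi\|\le3$ for $\xi\in\{-1,1\}^J$, and a set of sign vectors, called \emph{free}, such that the following hold at every point of
\[
X=\{(z,t)\mid 0<t\le t_0,\ \|F(z)\|\le4t\}.
\]
\begin{enumerate}
\item If $d(z)\le t$, then every consistent sign vector is free.
\item If some consistent sign vector is free, then $d(z)\le2t$.
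\item If $d(z)>t$, then $\|F(z)/t-y\|\ge\frac14$ for every convex combination $y$ of the vectors $v_\xi$ with $\xi$ consistent.
\end{enumerate}
\end{proposition}

Both results are proved in Appendix B.

\section{Proof of Theorem \ref{thm:range}}

The proper equilibria of a game form a semialgebraic set by the Tarski--Seidenberg theorem, and a closed set by a diagonal argument. The same is true of the quasi-perfect equilibria. Both sets meet every essential component, by Proposition \ref{prop:proper} and van Damme's theorem. Proposition \ref{prop:index} now shows that each of (2) and (3) implies (1).

Assume (1). We construct one extensive-form game that yields both (2) and (3). In outline, a sponsor pays bonuses when he trembles, and sign players select the bonuses from the table of Proposition \ref{prop:table}. They learn the point $(z,t)$ from pairs of setters and checkers. Two monitors ensure that the original players do not err much more often than the sponsor pays. Steps 1--4 build the game, Steps 5--7 show that its quasi-perfect equilibria project into $K$, and Step 8 shows that every point of $K$ is the projection of a proper equilibrium.

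\step{1}{Players and Strategies}
Take $L$ from Lemma \ref{lem:residual} and the objects of Proposition \ref{prop:table}, and set $M=24L$. Let $D\ge1$ bound the degrees of the $P_j$. We define a normal-form game $\bar G$. Sans-serif letters, and $\xi$, denote functions of its pure strategy profile.

\begin{itemize}
\item Each \emph{insider} $n\in\N$ has, for every $s\in S_n$, the strategy $s$ and a primed strategy $s'$. In either case $\m s_n=s$.
\item Two \emph{monitors} $o_1,o_2$ have the strategies $Q$ (keep quiet), $C$ (complain), and a primed strategy $C'$. Let $\m q_i$ be the indicator that $o_i$ plays $Q$.
\item The \emph{sponsor} chooses $\m u\in\{0,1\}$, and the \emph{prober} chooses $\m p\in\{0,1\}$.
\item For $j=1,\dots,J$, a \emph{sign player} chooses $\xi_j\in\{-1,1\}$.
\item The \emph{free player} chooses $\m e$ among the $2m$ signed unit coordinate vectors of $\R^m$.
\end{itemize}

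Let $\Rev=\N\cup\{o_1,o_2\}$. For $n\in\Rev$, let $\m x_n$ be the indicator that $n$ uses a primed strategy. Define
\[
\m t=M\m u,\qquad
\m y=\begin{cases}\m e&\text{if $\xi$ is free,}\\ v_\xi&\text{otherwise,}\end{cases}
\qquad
\m z_{n,s}=1_{\{\m s_n=s\}}+G_n(s,\m s_{-n})+\m t\,\m y_{n,s}.
\]
Write $\m w=(\m z,\m t)\in\R^{m+1}$, and choose $W$ greater than all values of all the $|\m w_i|$. The remaining players are these.

\begin{itemize}
\item For each $i=1,\dots,m+1$ and $l=1,\dots,D$, a \emph{setter} chooses $\m a_{il}\in\{-W,W\}$ and a \emph{checker} chooses $\m c_{il}\in\{-1,1\}$.
\end{itemize}

\step{2}{Payoffs}
Let $\hat P_j(\m a)$ be obtained from the polynomial $P_j(w)$ by replacing each power $w_i^h$, in each monomial, with $\m a_{i1}\cdots\m a_{ih}$. The payoffs in $\bar G$ are:
\[
\begin{array}{ll}
\text{insider }n: & G_n(\m s)+\m t\,\m y_{n,\m s_n}-\m u\,\m x_n\\[3pt]
\text{monitor }o_i: & (1-\m q_i)\bigl(\sum_{n\in\Rev\setminus\{o_i\}}\m x_n-\m u\bigr)-\m u\,\m x_{o_i}\\[3pt]
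\text{sponsor}: & \m u\,\bigl(\sum_{n\in\Rev}\m x_n-\m q_1\m q_2\bigr)\\[3pt]
\text{prober}: & -\m p\\[3pt]
\text{sign player }j: & \m p\,\xi_j\hat P_j(\m a)\\[3pt]
\text{free player}: & 0\\[3pt]
\text{setter }(i,l): & \m p\,\m a_{il}\,\m c_{il}\\[3pt]
\text{checker }(i,l): & \m p\,\m c_{il}\,(\m w_i-\m a_{il}).
\end{array}
\]
For a mixed profile $\bar\s$, let $\s\in\Sigma$ be the profile of distributions of the $\m s_n$. Let $\eta$, $\pi$, and $\theta_n$ be the expectations of $\m u$, $\m p$, and $\m x_n$. Let $q_i,t,y,z,w,a_{il}$ be the expectations of the corresponding sans-serif variables. Since the players randomize independently,
\begin{equation}\label{eq:means}
t=M\eta,\qquad \|y\|\le3,\qquad z=\iota(\s)+ty.
\end{equation}
Against $\bar\s$, insider $n$ earns $V_{n,s}(\s)+ty_{n,s}$ from $s$, and $\eta$ less from $s'$.

\step{3}{The Relationship between $G$ and $\bar G$}
Let $G^1$ be the restriction of $\bar G$ to unprimed strategies. Let $G^0$ be its further restriction to $\m u=\m p=0$. In $G^0$ the insiders receive $G_n(\m s)$ and all other players receive zero. So $G^0$ is a redescription of $G$.

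The game $G^1$ adds to $G^0$ the strategy $\m p=1$, which is strictly dominated, and the strategy $\m u=1$, which earns $-\m q_1\m q_2$ and is weakly dominated. Suppose that $\eta>0$ in an equilibrium of $G^1$. Then both monitors strictly prefer $Q$, so $\m u=1$ earns $-1$, a contradiction. The two added strategies are therefore irrelevant.

The game $\bar G$ adds to $G^1$ the primed strategies. Each earns $\m u$ less than its unprimed version and so is weakly dominated. Suppose that $\theta_n>0$ for some $n\in\Rev$ in an equilibrium of $\bar G$. Then $\eta=0$. Choose a monitor $o_i\ne n$. He earns a positive payoff from $C$, so $q_i=0$. But then $\m u=1$ earns at least $\theta_n>0$, contradicting $\eta=0$. So the primed strategies are irrelevant as well.

Thus $\bar G$ is a neutral extension of $G$. In each of its equilibria $\eta=0$, and the projection of the equilibrium is $\s$.

\step{4}{The Extensive Form}
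In the extensive-form game $\Gamma$, no player observes any move of another. Each player outside $\Rev$ moves once, choosing a strategy of $\bar G$. Each player in $\Rev$ first names one of his unprimed strategies. Then, recalling what he named, he either confirms it or replaces it by any one of his primed strategies. The payoffs are those of $\bar G$ at the final choices. The normal form of $\Gamma$ is a redescription of $\bar G$ with no added players, and hence is a neutral extension of $G$.

\step{5}{Bounding the Mistakes}
Let $b$ be a quasi-perfect equilibrium of $\Gamma$, with associated sequence $b^k$. Let $\bar\s^k$ be the completely mixed profile of $\bar G$ induced by $b^k$, and mark the quantities of Step 2 with a superscript $k$. The limit of $\bar\s^k$ is an equilibrium of $\bar G$, so $\eta^k$ and $t^k$ tend to zero. Write $\s$ and $y$ for the limits of $\s^k$ and $y^k$. For each player outside $\Rev$, every strategy used in the limit is a best reply to every $\bar\s^k$.

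Discard finitely many terms, so that every action with probability zero under $b$ has probability less than $\frac13$ under every $b^k$. Fix $k$ and $n\in\Rev$. Suppose that an unprimed strategy of $n$ is strictly worse against $\bar\s^k$ than some primed strategy. Then confirming it is not optimal against $b^k$. So under $b^k$, conditional on being named, it is replaced at least twice as often as it is confirmed. Summing over such strategies gives:
\begin{equation}\label{eq:cap}
\parbox{0.8\textwidth}{The unprimed strategies of $n$ that are strictly worse against $\bar\s^k$ than some primed strategy have total probability at most $\theta^k_n/2$.}
\end{equation}

The sponsor plays $\m u=0$ in the limit. This is a best reply to $\bar\s^k$, so
\[
0<\theta^k_{o_1}\le\sum_{n\in\Rev}\theta_n^k\le q_1^kq_2^k\le q_1^k .
\]
By \eqref{eq:cap}, then, $Q$ is not strictly worse than $C'$ for monitor $o_1$. As $Q$ earns zero and $C'$ earns $\sum_{n\in\Rev\setminus\{o_1\}}\theta^k_n-2\eta^k$, we obtain $\theta_n^k\le2\eta^k$ for every insider $n$.

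Now consider the $s\in S_n$ for which $V_{n,s}(\s^k)+t^ky^k_{n,s}$ is more than $\eta^k$ below its maximum. Each is strictly worse than the primed version of a maximizer. Their unprimed versions have total probability at most $\theta_n^k/2$ by \eqref{eq:cap}, and their primed versions at most $\theta_n^k$. So they have total probability at most $3\eta^k$ under $\s_n^k$. Apply Lemma \ref{lem:residual} with $\beta=t^ky^k$ and $\e=3\eta^k$. By \eqref{eq:means} and the choice of $M$,
\begin{equation}\label{eq:close}
\|F(z^k)/t^k-y^k\|\le 3L/M=\tfrac18 .
\end{equation}
In particular, $(z^k,t^k)\in X$ for all large $k$.

\step{6}{Exact Measurement}
We claim that $a^k_{il}=w_i^k$ for all $i,l$ and all large $k$. Suppose that $a^k_{il}<w^k_i$ for infinitely many $k$. Since $\pi^k>0$, the checker's only best reply to these $\bar\s^k$ is $\m c_{il}=1$, and he plays it with probability one in the limit. Then the expectation of $\m c_{il}$ is positive for large $k$, so the setter plays $W$ with probability one in the limit. Hence $a^k_{il}\to W>\max|\m w_i|$, a contradiction. The opposite inequality is excluded in the same way.

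The setters randomize independently. So for large $k$ the expectation of $\hat P_j(\m a)$ is $P_j(z^k,t^k)$, and sign player $j$ earns $\pi^k\xi_jP_j(z^k,t^k)$ from $\xi_j$. Let $\Xi$ be the set of sign vectors that have positive probability in the limit. It follows that every $\xi\in\Xi$ is consistent with $(z^k,t^k)$ for all large $k$.

\step{7}{Quasi-Perfect Equilibria Project into $K$}
Suppose that no member of $\Xi$ is free. Then $y$ is a convex combination of the $v_\xi$ with $\xi\in\Xi$. For large $k$, part (1) of Proposition \ref{prop:table} gives $d(z^k)>t^k$, and part (3) gives $\|F(z^k)/t^k-y\|\ge\frac14$. Since $y^k\to y$, this contradicts \eqref{eq:close}.

So some member of $\Xi$ is free, and part (2) gives $d(z^k)\le2t^k\to0$. By \eqref{eq:means}, $z^k\to\iota(\s)$, and hence $\iota(\s)\in\iota(K)$. Since $\s$ is an equilibrium of $G$, we conclude that $\s=r(\iota(\s))\in K$.

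\step{8}{Every Point of $K$ Is Attained}
Fix $\s^*\in K$. For each small $\e>0$ we construct a $2\sqrt\e$-proper profile of $\bar G$. The constants implicit in $O(\cdot)$ do not depend on $\e$. Set $\eta=\sqrt\e$, $t=M\eta$, and $\pi=\e$. Let each monitor play $Q,C,C'$ with probabilities $1-\e-\e^2,\e,\e^2$.

For insider $n$, assign the \emph{target payoff} $V_{n,s}(\s^*)$ to $s$ and $V_{n,s}(\s^*)-\eta$ to $s'$. Let $\kappa(\bar s)$ be the number of his strategies with a strictly higher target payoff than $\bar s$. Give probability $\e^{1+\kappa(\bar s)}$ to each $\bar s$ outside the support of $\s^*_n$, and allot the rest in proportion to $\s^*_n$. The strategies in the support have the highest target payoff. So, for small $\e$, a strategy with a lower target payoff than another has at most $\e$ times its probability. The induced profile $\s$ of $G$ satisfies $\s=\s^*+O(\e)$, and $\theta_n=O(\e^2)$ for all $n\in\Rev$.

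Define
\[
y^\e=\frac{V(\s^*)-V(\s)}{t}=O(\sqrt\e),\qquad z^\e=\iota(\s)+ty^\e=\iota(\s^*)+O(\e).
\]
The map $F$ is Lipschitz and vanishes at $\iota(\s^*)$. Hence, for small $\e$, we have $(z^\e,t)\in X$ and $d(z^\e)\le t$. Choose $\xi^\e$ consistent with $(z^\e,t)$. It is free, by Proposition \ref{prop:table}(1). Let sign player $j$ play $\xi^\e_j$ with probability $1-\e$.

The sign vector is then free with probability $\mu\ge1-J\e$. The expectation of $\m y$ is $\mu$ times that of $\m e$, plus a term $O(\e)$ that does not depend on the free player's strategy. The expectations of $\m e$ under completely mixed strategies fill a neighborhood of the origin. So the free player has a completely mixed strategy for which $y=y^\e$, and then $w=(z^\e,t)$. Finally, let each setter randomize so that $a_{il}=w_i$, which is possible since $|w_i|<W$, and let each checker randomize equally.

At this completely mixed profile:
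\begin{itemize}
\item the insiders' payoffs are exactly their target payoffs;
\item a monitor earns $0$, $O(\e^2)-\eta$, and $O(\e^2)-2\eta$ from $Q$, $C$, and $C'$;
\item the sponsor and the prober strictly prefer $0$;
\item sign player $j$ has $\xi_j^\e$ as a best reply;
\item the free player, the setters, and the checkers are indifferent.
\end{itemize}
Hence the profile is $2\sqrt\e$-proper for small $\e$. Dividing the probability of each strategy equally among its duplicates gives an $O(\sqrt\e)$-proper profile of the normal form of $\Gamma$. A limit point as $\e\to0$ is a proper equilibrium that projects to $\s^*$.

Proper equilibria are quasi-perfect. So Steps 7 and 8 show that the proper equilibria and the quasi-perfect equilibria both project onto $K$. This proves (2) and (3). \hfill$\Box$

\section{Some Remarks on What Remains}

Steps 5--7 use only that $b$ is a Nash equilibrium and that each player's \emph{last} move is optimal against every $b^k$. Selten's extensive-form perfect equilibria have these properties too. The second assertion of Theorem \ref{thm:axioms} therefore holds if Axiom B is phrased with that concept. Sequential equilibria impose optimality only against limiting beliefs, and Step 6 does not apply to them. We do not know what the axioms imply if Axiom B asks only for a sequential equilibrium.

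The number of dummy players in our construction depends on the game. Section \ref{sec:indep} shows that they cannot be eliminated altogether, but we have not tried to find the least number that suffices.

Finally, we have not extended the other theorem of GW, on stability. The sponsor's bonuses are arbitrary payoff perturbations. Axiom D allows them, whereas the weaker Axiom D$^*$ of GW does not, and the question of what Axioms B, D$^*$, and I$^*$ imply in nongeneric games is not addressed here.

\appendix

\section{Verifying the Axioms}

\begin{proof}[Proof of Proposition \ref{prop:proper}]
Given $\e_n\in(0,1)$ for each $n$, let $\Phi(\s)$ be the set of $\tau\in\Sigma$ such that, for all $n$, $s$, and $s'$,
\begin{equation}\label{eq:myerson}
\tau_{n,s}\ge\e_n^{|S_n|}/|S_n|,\qquad\text{and}\qquad \tau_{n,s}\le\e_n\tau_{n,s'}\ \text{ if }\ V_{n,s}(\s)<V_{n,s'}(\s).
\end{equation}
This is Myerson's correspondence \cite{My}. It is upper semicontinuous with nonempty convex values, and its fixed points are $(\max_n\e_n)$-proper. Each point of $\Phi(\s)$ is within $O(\max_n\e_n)$ of $\BR(\s)$. By the continuity of the index, when the $\e_n$ are small, $\Phi$ has a fixed point in a given closed isolating neighborhood of an essential component. A limit of such points is a proper equilibrium in the component.
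\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:index}]
The argument is that of Proposition A.1 of GW. It suffices to consider one step of the extension, from $G$ to a game $\bar G$ with best-reply correspondence $\overline{\BR}$. For an addition of irrelevant strategies, the components are unchanged and $\Sigma$ is a face of $\bar\Sigma$. For a redescription, the equilibria of $\bar G$ are the preimages of those of $G$. As $f$ is a continuous surjection of compact sets with convex fibers, the components of $\bar G$ are the sets $f^{-1}(C)$. In this case identify $\Sigma$ with a face of $\bar\Sigma$ by choosing one copy of each strategy of $G$ and one strategy for each dummy player.

In both cases $f^{-1}(C)\cap\Sigma=C$, and $\Psi(\bar\s)=\overline{\BR}(\bar\s)\cap\Sigma$ is nonempty for every $\bar\s$. The correspondence $\Psi$ is a convex-valued upper semicontinuous selection of $\overline{\BR}$. The linear homotopy between the two has only equilibria as fixed points, so they have the same index near $f^{-1}(C)$. Since $\Psi$ takes its values in $\Sigma$, this index equals that of its restriction to $\Sigma$, which is $\BR$.
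\end{proof}

\section{Proofs of Lemma \ref{lem:residual} and Proposition \ref{prop:table}}

\begin{proof}[Proof of Lemma \ref{lem:residual}]
Let $x=V(\s)+\beta$ and $z=\s+x$. Call $s\in S_n$ good if $x_{n,s}$ is within $\e$ of the largest coordinate of $x_n$. Obtain $\tilde x$ from $x$ by raising the coordinates of the good strategies to that maximum. Obtain $\tilde\s$ from $\s$ by moving the probability of all other strategies to a good one. Then $\|\tilde x-x\|\le\sqrt m\,\e$, $\|\tilde\s-\s\|\le2\sqrt m\,\e$, and $r(\tilde\s+\tilde x)=\tilde\s$. As $r$ is nonexpansive,
\[
\|r(z)-\s\|\le\|z-\tilde\s-\tilde x\|+\|\tilde\s-\s\|\le5\sqrt m\,\e .
\]
Now $F(z)-\beta=\iota(\s)-\iota(r(z))$. So we may take $L$ to be $5\sqrt m$ times a positive Lipschitz constant for $\iota$ on $\Sigma$.
\end{proof}

The proof of Proposition \ref{prop:table} uses three classical theorems.

\smallskip\noindent\emph{Hopf's extension theorem.} Let $\Omega\subset\R^m$, $m\ge2$, be bounded, open, and connected. Let $h:\bar\Omega\to\R^m$ be continuous, with no zeros on $\partial\Omega$ and with degree zero. Then $h|_{\partial\Omega}$ has a continuous extension to $\bar\Omega$ without zeros. (Apply \cite[Chapter 5, Theorem 1.8]{H} to a compact connected $m$-manifold with boundary in $\Omega$ whose interior contains the zeros of $h$.)

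\smallskip\noindent\emph{Hardt's triviality theorem} \cite[Theorem 9.3.2]{BCR}. Let $p:Z\to T$ be a continuous semialgebraic map, and let finitely many semialgebraic subsets of $Z$ be given. Then $T$ has a finite semialgebraic partition such that, for each piece $T'$, there is a semialgebraic homeomorphism of $p^{-1}(T')$ with a product $T'\times Z'$. Under it, $p$ becomes the projection to $T'$, and each given subset becomes the product of $T'$ with a subset of $Z'$.

\smallskip\noindent\emph{The finiteness theorem} \cite[Theorem 2.7.2]{BCR}. Every closed semialgebraic subset of a Euclidean space is a finite union of sets of the form $\{p_1\ge0,\dots,p_l\ge0\}$, with $p_1,\dots,p_l$ polynomials.

\smallskip
We first construct a bonus rule at a single scale.

\begin{lemma}\label{lem:one}
For each $t>0$ there is a continuous map $g_t:\R^m\to\R^m$ with $\|g_t\|\le2$ such that $\|F(z)/t-g_t(z)\|\ge1$ whenever $d(z)\ge t$.
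\end{lemma}

\begin{proof}
The set $\{\|F\|<t\}$ is bounded, open, and semialgebraic. Let $\Omega$ be one of its finitely many connected components. On $\partial\Omega$ we have $\|F/t\|=1$. We construct a continuous map $e$ from $\bar\Omega$ to the closed unit ball such that $e=F/t$ on $\partial\Omega$, and $\|e(z)\|=1$ whenever $d(z)\ge t$.

Each component of $F^{-1}(0)$ is contained in $\Omega$ or disjoint from it. If $\Omega$ misses $\iota(K)$, then the components that it contains are all inessential, so $F$ has degree zero on $\Omega$. Apply Hopf's theorem to $F/t$ and normalize the extension to obtain $e$.

If $\Omega$ contains a point of $\iota(K)$, let $U\subset\Omega$ be a closed ball centered there, with radius less than $t$. Choose a map $e$ from $U$ to the unit ball that sends $\partial U$ to the unit sphere with degree equal to that of $F$ on $\Omega$. This is possible because $m\ge2$. Extend $e$ continuously to $\bar\Omega$ so that it equals $F/t$ on $\partial\Omega$. By additivity, the extension has degree zero on the connected open set $\Omega\setminus U$. Using Hopf's theorem and normalizing, replace it there by a map into the unit sphere with the same boundary values. Since $d<t$ on $U$, the resulting map $e$ is as required.

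Define $g_t=F/t-e$ on each $\bar\Omega$, and $g_t=0$ where $\|F\|\ge t$. The definitions agree on the boundaries, and $g_t$ has the stated properties.
\end{proof}

Next we carry this rule to all smaller scales.

\begin{lemma}\label{lem:all}
There exist $t_0>0$ and a continuous semialgebraic map $g:X\to\R^m$, with $X$ as in Proposition \ref{prop:table}, such that $\|g\|\le3$ and $\|F(z)/t-g(z,t)\|\ge\frac12$ whenever $d(z)\ge t$.
\end{lemma}

\begin{proof}
Let $Z=\{(z,t)\mid t>0,\ \|F(z)\|\le4t\}$. Cover the closed ball of radius $4$ by finitely many cubes $\Delta_i$ of diameter at most $\frac14$. Apply Hardt's theorem to the projection $(z,t)\mapsto t$ from $Z$ to $(0,\infty)$, with the subsets $\{F(z)/t\in\Delta_i\}$ and $\{d(z)\ge t\}$. One piece of the partition contains an interval $(0,t_0]$, and this defines $X$.

Moving along the trivialization to the fiber over $t_0$ gives a continuous semialgebraic map $\rho$ from $X$ to the compact set $Z_0=\{z\mid\|F(z)\|\le4t_0\}$. The point $(\rho(z,t),t_0)$ belongs to the same listed subsets as $(z,t)$. Therefore, writing $\hat z=\rho(z,t)$,
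\[
\|F(z)/t-F(\hat z)/t_0\|\le\tfrac14,\qquad\text{and}\qquad d(z)\ge t\ \Longrightarrow\ d(\hat z)\ge t_0 .
\]
Choose a polynomial map $\hat g$ within $\frac14$ of $g_{t_0}$ on $Z_0$, and put $g=\hat g\circ\rho$. Then $\|g\|\le\frac94$. If $d(z)\ge t$, Lemma \ref{lem:one} at the point $\hat z$ gives $\|F(z)/t-g(z,t)\|\ge1-\frac14-\frac14$.
\end{proof}

The map $g$ may become arbitrarily steep as $t\to0$. Nevertheless, finitely many weak polynomial inequalities determine it to any fixed accuracy.

\begin{lemma}\label{lem:signs}
Let $h$ be a bounded continuous semialgebraic map from a semialgebraic set $X$ to a Euclidean space, and let $\delta>0$. There are polynomials $P_1,\dots,P_J$ such that $\|h(x)-h(x')\|\le\delta$ whenever $x,x'\in X$ have a consistent sign vector in common.
\end{lemma}

\begin{proof}
Cover the range of $h$ by finitely many closed cubes $\Delta$ of diameter at most $\delta/2$. Let $A_\Delta$ be the closure of $h^{-1}(\Delta)$ in the ambient Euclidean space of $X$. By continuity, $A_\Delta\cap X=h^{-1}(\Delta)$. Represent each $A_\Delta$ by the finiteness theorem. Let the $P_j$ be all the differences of two polynomials that occur in these representations.

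Suppose that $\|h(x)-h(x')\|>\delta$. Choose cubes $\Delta\ni h(x)$ and $\Delta'\ni h(x')$, which are necessarily disjoint. Then $x\in A_\Delta$ and $x'\notin A_\Delta$. So some polynomial $p$ in the representation of $A_\Delta$ has $p(x)\ge0>p(x')$. Likewise some $p'$ in the representation of $A_{\Delta'}$ has $p'(x')\ge0>p'(x)$. The difference $p-p'$ is strictly positive at $x$ and strictly negative at $x'$. Hence no sign vector is consistent with both points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:table}]
Take $t_0$ and $g$ from Lemma \ref{lem:all}. Apply Lemma \ref{lem:signs} with $\delta=\frac14$ to the map
\[
h(z,t)=\bigl(g(z,t),\ \min\{d(z)/t,\,3\}\bigr).
\]
Let $X_\xi$ be the set of points of $X$ with which $\xi$ is consistent. Let $v_\xi$ be the value of $g$ at some point of $X_\xi$, or zero if $X_\xi$ is empty. Call $\xi$ free if $X_\xi$ contains a point with $d(z)\le t$.

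Part (1) holds by definition. If $\xi$ is free, then the last coordinate of $h$ is at most $\frac54$ throughout $X_\xi$, which gives part (2). For part (3), each $v_\xi$ with $\xi$ consistent with $(z,t)$ is within $\frac14$ of $g(z,t)$, and so is every convex combination $y$ of these vectors. Lemma \ref{lem:all} now gives $\|F(z)/t-y\|\ge\frac12-\frac14$.
\end{proof}

\end{document}
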